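\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tot}{\mathrm{tot}}
\newcommand{\diag}{\operatorname{diag}}
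\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\detp}{\operatorname{det}'}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{Poles, primes, and mutants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two alternating knots of prime determinant have the same colored Jones polynomials if and only if they are mutants. In particular, the holomorphic curve counts of Ekholm and Shende determine the mutation class of such a knot among alternating knots.

The proof passes from quantum invariants to Heegaard Floer homology. The poles of the colored Jones function at a root of the Alexander polynomial determine the Reidemeister torsion along a curve of representations of the knot group. We continue this curve $p$-adically to a dihedral representation, where the torsion is a Fourier coefficient of the correction terms of the double branched cover.
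\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The HOMFLYPT polynomial of a link counts holomorphic curves with boundary on its conormal \cite{ES}, and so do its colored versions \cite{EScolored}. The conormal of a knot retains essentially everything: its Legendrian boundary determines the knot \cite{Shende,ENS}. To ask how much the counts retain is to ask whether quantum invariants separate knots, a long-standing problem \cite[Conjecture 3.2]{Ohtsuki}. In this article we settle it, up to mutation, for alternating knots of prime determinant. Only the $\mathfrak{sl}_2$ specialization is needed, and for that specialization the answer is sharp.

\subsection{Alternating knots}
Knots are unoriented and lie in the oriented $3$-sphere. We write $J_{K,d}$ for the Jones polynomial of $K$ colored by the $d$-dimensional representation, normalized to be $1$ on the unknot. We write $\Delta_K$ for the Alexander polynomial, $\Sigma(K)$ for the double branched cover, and $\det K=|\Delta_K(-1)|$ for the order of $H_1(\Sigma(K))$. Two knots are \emph{mutants} if they are related by a sequence of Conway mutations.

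Morton and Traczyk showed that mutants have the same colored Jones polynomials \cite{MT}. The converse was asked in \cite[Problem 1.91]{Kirby}. It fails for general knots \cite{ST,DGST}; see also \cite{GL}. We prove it in the following case.

\begin{theorem}\label{thm:main}
Let $K$ and $K'$ be alternating knots, and assume that $\det K$ is prime. Then $J_{K,d}=J_{K',d}$ for all $d$ if and only if $K$ and $K'$ are mutants.
\end{theorem}

There is no hypothesis on the bridge number, the amount of twisting, or the character variety. Examples are easy to produce. If the two resolutions of a crossing in an alternating diagram have coprime determinants, then inserting more crossings there runs the determinant through an arithmetic progression containing infinitely many primes.

The polynomials $J_{K,d}$ are determined by the HOMFLYPT polynomials of the zero-framed parallels of $K$. By \cite[Theorem 1.1]{ES}, these are skein-valued counts of holomorphic curves in the resolved conifold, with boundary on the conormals of the parallels.

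\begin{corollary}
Let $K$ and $K'$ be alternating knots with $\det K$ prime. Suppose that their parallels have the same curve counts, or that $K$ and $K'$ have the same rational Vassiliev invariants. Then $K$ and $K'$ are mutants. If $K$ has no essential Conway sphere, then they are isotopic.
\end{corollary}

\subsection{Torsion from poles}
Let us sketch the proof. Greene showed that the Heegaard Floer correction terms of $\Sigma(K)$ determine an alternating knot up to mutation \cite{Greene}. Up to an additive constant, these carry the same information as the abelian Reidemeister torsions $\hat\tau(\Sigma(K),\chi)$ \cite{Rustamov}. The latter are torsions of dihedral representations of the knot group. So we must extract the torsion of certain nonabelian representations from the colored Jones polynomials.

The polynomials assemble into Rozansky's loop expansion \cite{Rozansky},
\[
J_{K,d}(e^h)=\Jj_K(e^{dh},h),\qquad
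\Jj_K(m,h)=\frac{1}{\Delta_K(m^2)}+O(h)\ \in\ \Q(m)[[h]].
\]
This is perturbation theory around abelian representations. Its coefficients have poles at the roots of $\Delta_K$, and at a simple root a curve of irreducible representations branches off from the abelian ones \cite{HPS}. We show in Theorem \ref{thm:pole} that the polar parts, taken to all orders in $h$, determine both the meridian eigenvalue and the adjoint torsion along this curve.

Such a statement is expected from Chern--Simons theory. Residues at abelian connections describe irreducible ones for Seifert manifolds and torus knots \cite{RozanskyResidue,DK}. Poles of the loop expansion were compared with signatures in \cite{Garoufalidis}. That the torsion should be the one-loop term along the character variety is discussed in \cite{GM,CM,Marche}.

\subsection{From poles to primes}
Over $\C$, there is no evident reason for this curve to contain a dihedral representation, and no evident way to recognize one on it. Both difficulties disappear $p$-adically. A dihedral representation of order $p$ is abelian modulo $p$. If $p$ divides $\det K$ exactly once, its residue disk also contains a simple root of $\Delta_K$. Eisenstein's criterion then shows that every irreducible representation in this disk with traceless meridian is dihedral. We obtain the following result, in which the knots need not be alternating.

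\begin{theorem}\label{thm:torsion}
Let $K$ and $K'$ be knots with the same colored Jones polynomials, and let $p$ be a prime dividing $\det K$ exactly once. Then there are characters $\chi$ of $H_1(\Sigma(K))$ and $\chi'$ of $H_1(\Sigma(K'))$, both of order $p$, such that
\[
\hat\tau(\Sigma(K),\chi)=\pm\,\hat\tau(\Sigma(K'),\chi').
\]
\end{theorem}

The use of congruences between reducible and irreducible representations comes from number theory \cite{Ribet}, and $p$-adic deformations of knot group representations are studied in \cite{MTTU}. For two-bridge knots, a prime determinant is known to force irreducibility of the curve of nonabelian characters over $\Q$; compare \cite{Burde}.

\begin{remark}
These results fall short of the general separation problem. We do not treat composite determinants, and we do not show that colored HOMFLYPT polynomials separate mutants. Section \ref{sec:beyond} explains what is missing.
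\end{remark}

\section{The colored Jones function as a formal integral}\label{sec:integral}
In this section we write $\Jj_K$ as a formal Gaussian integral, and compute its phase and leading amplitude. The existence of such an expression is in essence due to Rozansky \cite{Rozansky}; see also \cite{BV}. The classical limit of the braiding is that of Kashaev and Reshetikhin \cite{KR}.

\subsection{Formal Gaussian integrals}
Let $z$ and $w$ be $r$-tuples of variables, of weights $1$ and $-1$. Let $\Bbbk$ be a $\Q$-algebra. Consider series $\Phi\in\Bbbk[[z,w]]$ and $a\in\Bbbk[[z,w,h]]$ of weight zero, where $\Phi=-z^TQw+\cdots$ and $Q$ is invertible. Define
\[
\int a\,e^{\Phi/h}=\frac1{\det Q}\,
\exp\bigl(h\,\partial_w^TQ^{-1}\partial_z\bigr)
\Bigl(a\,e^{(\Phi+z^TQw)/h}\Bigr)\Big|_{z=w=0}\ \in\ \Bbbk[[h]].
\]
This is the series produced by the method of stationary phase \cite[Section 7.7]{Hormander}. We use its standard formal properties. The variables may be integrated in stages, and a weight-preserving change of variables multiplies $a$ by the Jacobian.

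\subsection{The braiding and its classical limit}
Put $q=e^h$ and $\Bbbk=\Q[m^{\pm1},(m^2-1)^{-1}]$. Let $\Ww_n$ be the Weyl algebra over $\Bbbk$ on $z_1,\dots,z_n,w_1,\dots,w_n$, with $[w_j,z_j]=h$, completed in $z,w,h$. Its elements of any fixed weight act faithfully on $\Bbbk[[h]][z]$, with $w_j=h\partial_{z_j}$.

Let $*$ be the anti-automorphism that fixes $z_j,w_j,m$ and sends $h$ to $-h$. On Weyl symbols, that is, for symmetric ordering, $*$ just changes the sign of $h$. We therefore call its fixed elements \emph{even}.

In $\Ww_1$, put $\nu=\frac12(zw+wz)$ and $g(t)=t^{-1}(e^t-e^{-t})(me^{-t}-m^{-1}e^t)$. Note that $g(0)=2(m-m^{-1})$ is a unit. The elements
\[
\sK=me^{-2\nu},\qquad \sF=z,\qquad \sE=g(\nu+\tfrac h2)\,w=w\,g(\nu-\tfrac h2)
\]
are even. They act by
\[
\sK z^k=mq^{-2k-1}z^k,\qquad
\sE z^k=(q^k-q^{-k})(mq^{-k}-m^{-1}q^k)z^{k-1}.
\]
This is the Verma module of $U_q(\mathfrak{sl}_2)$, with the usual generators $E,F$ multiplied by $q-q^{-1}$. At $m=q^d$, its quotient by the span of the $z^k$ with $k\ge d$ is the $d$-dimensional representation.

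We use the coproduct
\[
\Delta\sE=\sE\otimes\sK+1\otimes\sE,\qquad
\Delta\sF=\sF\otimes1+\sK^{-1}\otimes\sF,\qquad
\Delta\sK=\sK\otimes\sK.
\]
The braiding \cite[Chapter XVII]{Kassel}, rescaled to fix the polynomial $1$, is
\[
R=P\,(q/m)^{N_1+N_2}q^{2N_1N_2}
\sum_{k\ge0}\frac{q^{k(k-1)/2}}{\prod_{j=1}^k(q^j-q^{-j})}\,\sE^k\otimes\sF^k,
\]
where $P$ is the flip and $N_j=z_j\partial_{z_j}$. It preserves degree, its matrix entries are Laurent polynomials in $m$ and $q$, and it commutes with the coproduct. From the formula,
\begin{equation}\label{eq:R}
R^{-1}(\sK\otimes\sE)R=\sE\otimes1,\qquad
R^{-1}(\sF\otimes\sK^{-1})R=1\otimes\sF.
\end{equation}

At $h=0$ we have $\sK=me^{-2zw}$, $\sF=z$ and $\sE=wg(zw)$. Set
\[
b_+=\begin{pmatrix}1&-\sE\\0&\sK\end{pmatrix},\qquad
b_-=\begin{pmatrix}\sK&0\\ \sK\sF&1\end{pmatrix},\qquad
b_-b_+^{-1}=\begin{pmatrix}\sK&\sE\\ \sK\sF&\sK^{-1}+\sE\sF\end{pmatrix}.
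\]
The coproduct is matrix multiplication of the $b_+$, and of the $b_-$. The matrix $b_-b_+^{-1}$ lies in the conjugacy class $C_m\subset\SL_2$ of $\diag(m,m^{-1})$. For $n$ strands, define $X_1,\dots,X_n$ by
\[
X_1\cdots X_j=(b_-^1\cdots b_-^j)(b_+^1\cdots b_+^j)^{-1}.
\]
Then $X_j$ is the conjugate of $b^j_-(b^j_+)^{-1}$ by $b_+^1\cdots b_+^{j-1}$. Hence $(z,w)$ are formal coordinates on $C_m^n$ at the point where all $X_j=\diag(m,m^{-1})$. Conjugation by $\diag(t,t^{-1})$ acts by $(z,w)\mapsto(t^{-2}z,t^2w)$.

The braid group acts on $C_m^n$ by the Artin maps
\[
(X_j,X_{j+1})\mapsto(X_{j+1},X_{j+1}^{-1}X_jX_{j+1}).
\]
For a braid $\beta$, we write $\beta(z,w)=(\tilde z,\tilde w)$ for this action, and $B$ for the corresponding product of operators $R^{\pm1}$.

\begin{lemma}\label{l:auto}
Conjugation $f\mapsto B^{-1}fB$ defines a continuous automorphism $\alpha$ of $\Ww_n$. It commutes with $*$, and modulo $h$ it is the pullback by $\beta$.
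\end{lemma}

\begin{proof}
It suffices to treat $B=R$. By \eqref{eq:R}, conjugation carries
\[
(\sK\otimes\sE,\ \sF\otimes\sK^{-1},\ \Delta\sE,\ \Delta\sF)
\quad\text{to}\quad
(\sE\otimes1,\ 1\otimes\sF,\ \Delta\sE,\ \Delta\sF).
\]
Each quadruple consists of even elements of weight $\pm1$ whose linear parts form a basis of the linear forms. So each generates $\Ww_2$ topologically. This gives $\alpha$, and $*\alpha*=\alpha$ since the two agree on generators.

Modulo $h$, each quadruple is a coordinate system. It is therefore enough to check that the Artin map obeys the same four relations. It preserves $X_1X_2$, hence $\Delta\sE$, $\Delta\sF$ and $\Delta\sK$. The lower left entry of $\tilde X_1=X_2$ reads $\tilde\sK_1\tilde\sF_1=\sK_1\sK_2\sF_2$, that is, $\tilde\sF_1\tilde\sK_2^{-1}=\sF_2$. Finally, $X_1=\tilde X_1\tilde X_2\tilde X_1^{-1}$ is the conjugate of $\tilde b^2_-(\tilde b^2_+)^{-1}$ by $\tilde b_-^1$. The upper right entry gives $\sE_1=\tilde\sK_1\tilde\sE_2$.
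\end{proof}

\subsection{The kernel of a braid}
Let $A$ be the matrix of $B$ on linear polynomials at $h=0$. For $R$ it is
\[
\begin{pmatrix}1-m^{-2}&m^{-1}\\ m^{-1}&0\end{pmatrix}.
\]
So $A$ is the Burau matrix at $t=m^{-2}$, up to diagonal conjugation. In particular $\det A=\pm m^{-2\omega}$, where $\omega$ is the writhe of $\beta$.

We now regard $w$ as a commuting parameter, and call $\mathcal K(\tilde z,w)=(Be^{z\cdot w/h})|_{z=\tilde z}$ the \emph{kernel} of $B$.

\begin{lemma}\label{l:kernel}
We have $\mathcal K=e^{S/h}$, where $S=S_0+hS_1+\cdots\in\Q[m^{\pm1}][[\tilde z,w,h]]$ has weight zero and vanishes at $\tilde z=w=0$. Moreover $S_0=\tilde z^TAw+\cdots$, the graph of $\beta$ is given by
\[
z=\partial_wS_0,\qquad \tilde w=\partial_{\tilde z}S_0,
\]
and $e^{2S_1}=\det(\partial_{\tilde z}\partial_wS_0)/\det A$.
\end{lemma}

\begin{proof}
Let $f$ be one of the generators $z_j,w_j$. The identity $fB=B\alpha(f)$ says that $\mathcal K$ is annihilated by the Weyl-ordered operator
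\[
P_f=f(\tilde z,h\partial_{\tilde z})-\alpha(f)(h\partial_w,w).
\]
Such series act on $\mathcal K$, with $h$-adic convergence in each coefficient, because the part of $\mathcal K$ of degree $2k$ has a pole of order at most $k$ in $h$.

The matrix $\partial\tilde z/\partial z$ is invertible at the origin. So the linear parts of the $P_f$, together with $\tilde z$ and $w$, span all linear symbols. By successive approximation, for each of the $2n$ variables $v$, the operator $h\partial_v$ is congruent to a power series $\sigma_v(\tilde z,w,h)$ modulo the closed left ideal generated by the $P_f$. Then $h\partial_v\mathcal K=\sigma_v\mathcal K$. It follows that $S=h\log\mathcal K$ has no negative powers of $h$. Its coefficients lie in $\Q[m^{\pm1}]$ because those of $B$ do.

At order $h^0$, the equations $P_f\mathcal K=0$ say that $S_0$ generates the graph of $\beta$. By Lemma \ref{l:auto}, the Weyl symbol of $P_f$ has no term of order $h$. At order $h^1$ we therefore get the usual transport equation \cite[Section 5.3]{DH}: the half-density $e^{S_1}(d\tilde z\,dw)^{1/2}$ on the graph is invariant under the Hamiltonian vector field of $P_f$. In the coordinates $(\tilde z,\tilde w)$ on the graph, these are the coordinate vector fields up to sign. Hence $e^{2S_1}d\tilde z\,dw$ is a constant multiple of $d\tilde z\,d\tilde w$. The constant is fixed by $S_1(0)=0$.
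\end{proof}

\subsection{Closing the braid}
From now on the closure of $\beta$ is a knot $K$. Write $z'=(z_2,\dots,z_n)$ and $w'=(w_2,\dots,w_n)$, and set
\begin{align}
\Phi(z',w')&=S_0(0,z';0,w')-z'\cdot w',\label{eq:phase}\\
a(z',w',h)&=(m/q)^{n-1-\omega}
\exp\frac{S(0,q^{-2}z';0,w')-S_0(0,z';0,w')}{h}.\label{eq:amp}
\end{align}
The quadratic part of $\Phi$ has $Q=1-A'$, where $A'$ is $A$ without its first row and column. By the Burau formula, $\det Q$ is $\Delta_K(m^2)$ up to a signed power of $m$.

\begin{proposition}\label{p:loop}
The series $\Jj_K=\int a\,e^{\Phi/h}\in\Q[m^{\pm1},\Delta_K(m^2)^{-1}][[h]]$ satisfies $\Jj_K(e^{dh},h)=J_{K,d}(e^h)$ for all $d$.
\end{proposition}

\begin{proof}
The invariant $J_{K,d}$ is the partial quantum trace of the braid over the last $n-1$ strands, corrected for framing. We evaluate it on the highest weight vector of the first strand. With our normalization of $R$ this gives, at $m=q^d$,
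\begin{equation}\label{eq:trace}
J_{K,d}=(m/q)^{n-1-\omega}\sum_{\mathbf k=(0,k_2,\dots,k_n)}q^{-2|\mathbf k|}B_{\mathbf k\mathbf k}.
\end{equation}
A priori the sum is over $k_j<d$, but the remaining terms vanish. Indeed, the braiding respects the submodule spanned by the $z^k$ with $k\ge d$. So if $B_{\mathbf k\mathbf k}\ne0$, the set $\{j:k_j\ge d\}$ is invariant under the permutation of $\beta$. That permutation is an $n$-cycle and the set omits $1$, so the set is empty.

The sum over all $\mathbf k$ equals $\exp(h\partial_{z'}\cdot\partial_{w'})\,\mathcal K(0,q^{-2}z';0,w')$, evaluated at $z'=w'=0$. At $m=1$ the matrix $A$ is an $n$-cycle, so $A'$ is nilpotent. Hence $\sum_j(A')^j$ converges $(m-1)$-adically to $Q^{-1}$. By Wick's theorem, the right side of \eqref{eq:trace} converges in $\Q[[m-1,h]]$ to $\int a\,e^{\Phi/h}$.
\end{proof}

A series in $\Q[[m-1,h]]$ is determined by its values at all $m=e^{dh}$. So the colored Jones polynomials determine $\Jj_K$, and in particular $\Delta_K$. The coefficients of $J_{K,d}(e^h)$ are even polynomials in $d$ \cite{MM}, so $\Jj_K$ is invariant under $m\mapsto m^{-1}$. The mirror image $\bar K$ therefore satisfies
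\begin{equation}\label{eq:mirror}
\Jj_{\bar K}(m,h)=\Jj_K(m,-h).
\end{equation}

\section{Poles and torsion}\label{sec:poles}
In this section we show that the poles of $\Jj_K$ determine the torsion along a formal curve of irreducible representations.

\subsection{The torsion function}
The group $\pi$ of $K$ has Artin's presentation, with meridional generators $x_1,\dots,x_n$. Fixed points of $\beta$ on $C_m^n$ are representations $\rho\colon\pi\to\SL_2$ with $\rho(x_j)=X_j$. Let $\mu=X_1\cdots X_n$ and $\g=\mathfrak{sl}_2$. At a fixed point there is a complex
\begin{equation}\label{eq:complex}
\g\xrightarrow{\ \delta\ }T_\rho C_m^n\xrightarrow{\ d\beta-1\ }T_\rho C_m^n\xrightarrow{\ d\mu\,\mu^{-1}\ }\g,
\end{equation}
where $\delta$ is the derivative of conjugation. The kernel of $\delta$ is the centralizer of $\rho$ in $\g$, and so is the orthogonal complement of the image of the last map. Both vanish when $\rho$ is irreducible, by which we always mean absolutely irreducible.

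\begin{definition}
For $\rho$ irreducible and $m^2\neq1$, let $\Tt_\beta(\rho)$ be the determinant of
\[
d\beta-1\colon\operatorname{coker}\delta\to\ker d\mu.
\]
Both spaces carry the volume forms induced from one volume form on $\g$ and one on $T_\rho C_m^n$. The result does not depend on these choices.
\end{definition}

Thus $\Tt_\beta$ is the torsion of \eqref{eq:complex}, taken to be zero when the complex is not acyclic. It is a regular function, defined over $\Q$, on the variety of irreducible characters with $m^2\ne1$. It is a version of the adjoint torsion of \cite{Porti}, though we will use only the definition just given.

\subsection{Critical points}
We introduce some notation. Let $N$ be a square matrix, with a given nonzero vector $v$ and covector $\eta$ such that $Nv=0$ and $\eta N=0$. Define $\detp N$ by writing the adjugate of $N$ as $(\detp N)\,v\eta$. Up to sign, $\detp N$ is the torsion of the four-term complex with maps $v$, $N$, $\eta$.

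For the Hessian of a weight zero function at a nonzero critical point we take $v=(z',-w')$ and $\eta=v^T$. A weight-preserving change of variables then multiplies $\detp\Hess$ by the square of the Jacobian. So, writing $a_0=a|_{h=0}$, the ratio $\detp(\Hess\Phi)/a_0^2$ does not depend on the coordinates.

Let $k$ be a number field, and consider points with values in $k[[u^{1/2}]]$. We assume that $z'$ and $w'$ vanish at $u=0$, and that $m$ and $m^2-1$ do not.

\begin{lemma}\label{l:critical}
Let $(z',w')$ be such a critical point of $\Phi$, with $z'\ne0$ and $w'\ne0$. Then $(0,z';0,w')$ is an irreducible fixed point $\rho$ of $\beta$, and
\[
\frac{\detp(\Hess\Phi)}{a_0^2}=\pm4(m-m^{-1})^2\,\Tt_\beta(\rho).
\]
\end{lemma}

\begin{proof}
Consider the point of the graph of $\beta$ with $\tilde z=(0,z')$ and $w=(0,w')$. By Lemma \ref{l:kernel}, criticality says that $(\tilde z_j,\tilde w_j)=(z_j,w_j)$ for $j\ge2$. The products $b^1_\pm\cdots b^n_\pm$ are invariant under $\beta$, so the same holds for $j=1$. Thus we have a fixed point, with $z_1=w_1=0$.

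Since $X_1=\diag(m,m^{-1})$, an invariant line would be a coordinate axis. If $z_j\neq0$ then $X_j$ is not upper triangular. If $j$ is least with $w_j\ne0$ then $X_1\cdots X_j$ is not lower triangular. So $\rho$ is irreducible.

Write $\sE_\tot,\sF_\tot,\sK_\tot$ for the iterated coproducts, and put
\[
\sigma=\det(\partial_{\tilde z}\partial_wS_0),\qquad
G=(\tilde z'-z',\,\tilde w'-w'),\qquad
N=\frac{\partial G}{\partial(z',w')}.
\]
Here $G$ is regarded as a function of $(z,w)$. The matrix $N$ kills $v$. It is killed by $\eta=d(z'\cdot w')$, because $\sK_\tot=m^ne^{-2z\cdot w}$ is invariant. We now compute the three quantities in the statement.

\emph{The amplitude.} By \eqref{eq:amp}, at a critical point $a_0=m^{n-1-\omega}e^{S_1-2z'\cdot w'}$. Lemma \ref{l:kernel} and $\det A=\pm m^{-2\omega}$ give
\begin{equation}\label{eq:a0}
a_0^2=\pm\,\sigma\,\sK_\tot^2/m^2.
\end{equation}

\emph{The Hessian.} In the coordinates $(z,w)$, the matrix $d(z_1,w_1,G)$ is block triangular, with $\detp=\pm\detp N$. At our point $\partial\sF_\tot/\partial z_1=1$ and $\partial\sF_\tot/\partial w_1=0$. So the invariance of $\sF_\tot$ shows that $d(\tilde z_1-z_1)$ is a linear combination of the components of $dG$. We may therefore replace $z_1$ by $\tilde z_1$ without changing $\detp$.

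Passing to the coordinates $(\tilde z,w)$ multiplies $\detp$ by $\sigma$. In these coordinates $d(\tilde z_1,w_1,G)$ is again block triangular, and $G=(-\partial_{w'}\Phi,\partial_{z'}\Phi)$ on the slice $\tilde z_1=w_1=0$. Hence
\begin{equation}\label{eq:hess}
\detp(\Hess\Phi)=\pm\,\sigma\detp N.
\end{equation}

\emph{The torsion.} Give $\g$ the basis consisting of $\diag(1,-1)$ and the two elementary nilpotent matrices. In the coordinates given by $b_-b_+^{-1}$, the corresponding invariant volume form on $\SL_2$ is $\pm d\sK\,d\sE\,d\sF$. So we may take the last map of \eqref{eq:complex} to be $(d\sE_\tot,d\sF_\tot,d\sK_\tot)$.

We remove two acyclic pieces from \eqref{eq:complex}. On the left, the off-diagonal part of $\g$ maps isomorphically to the $(z_1,w_1)$-plane, with determinant $\pm(m-m^{-1})^2/(m\,g(0))$. On the right, the $(z_1,w_1)$-plane is killed by $d\sK_\tot$ and is mapped isomorphically by $(d\sE_\tot,d\sF_\tot)$, with determinant $\pm g(0)\sK_\tot/m$. What remains is the complex with maps $-2v$, $N$ and $-2\sK_\tot\eta$. Therefore
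\begin{equation}\label{eq:tors}
\Tt_\beta(\rho)=\pm\frac{m^2\detp N}{4(m-m^{-1})^2\,\sK_\tot^2}.
\end{equation}
The lemma follows from \eqref{eq:a0}, \eqref{eq:hess} and \eqref{eq:tors}.
\end{proof}

\subsection{The residue at a simple root}

\begin{definition}
A \emph{branch at $m_0$} is a representation $\rho\colon\pi\to\SL_2(k[[u^{1/2}]])$, with $k$ a number field, that is diagonal at $u=0$, is irreducible over the fraction field, and has $\rho(x_1)=\diag(m,m^{-1})$ with $m|_{u=0}=m_0$. We call the series $m$ its \emph{eigenvalue}.
\end{definition}

Suppose that $m_0^2$ is a simple root of $\Delta_K$. Since $\Delta_K(1)=\pm1$, we have $m_0^2\ne1$. Define
\begin{equation}\label{eq:psi}
\psi(u,h)=\Res_{\xi=0}\ e^{u\xi/h}\,\Jj_K(m_0e^\xi,h)\,d\xi,
\end{equation}
where the residue is taken for each coefficient of $\Jj_K$ separately. The coefficient of $h^j$ contributes $h^j$ times a polynomial in $u/h$.

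\begin{theorem}\label{thm:pole}
There are unique power series $W(u)=O(u^2)$ and $b(u)$, with $b(0)\ne0$, such that $\psi=e^{W/h}(b+O(h))$. There is a branch $\rho_u$ at $m_0$ with eigenvalue $m=m_0e^{W'(u)}$ such that
\begin{equation}\label{eq:oneloop}
\frac{W''(u)}{b(u)^2}=\pm4(m-m^{-1})^2\,\Tt_\beta(\rho_u).
\end{equation}
\end{theorem}

\begin{proof}
Work over $k[[\xi]]$, where $k=\Q(m_0)$ and $m=m_0e^\xi$. Since $\det Q$ has a simple zero, separate linear changes of $z'$ and $w'$ bring $Q$ to the form $\diag(\xi,1,\dots,1)$. By the equivariant formal Morse lemma, there are then coordinates $(z_0,z'',w_0,w'')$, of the same weights, in which
\[
\Phi=\Psi(\xi,I)-z''\cdot w'',\qquad I=z_0w_0,\qquad \Psi=-\xi I+O(I^2).
\]
Integrating out $z''$ and $w''$ gives $\Jj_K=\int c(\xi,I,h)\,e^{\Psi/h}$. Here $c$ is a power series, and $c_0=c|_{h=0}$ is the restriction of the amplitude $a_0$, expressed in the new coordinates, to $z''=w''=0$.

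We have $\int I^le^{-\xi I/h}=l!\,h^l\xi^{-l-1}$, and
\[
\Res_{\xi=0}\ e^{u\xi/h}\,\xi^j\,\frac{l!\,h^l}{\xi^{l+1}}\,d\xi
=\exp(h\partial_\xi\partial_I)(\xi^jI^l)\big|_{\xi=0,\,I=u}.
\]
Hence
\[
\psi=\exp(h\partial_\xi\partial_I)\bigl(c\,e^{(\Psi+\xi I)/h}\bigr)\big|_{\xi=0,\,I=u}.
\]
This is the formal integral over $(\xi,I)$ with amplitude $c$ and phase $\Psi+u\xi$. The phase has a unique critical point $(\xi(u),I(u))$ near the origin. It is nondegenerate, and is given by
\begin{equation}\label{eq:crit}
\Psi_\xi=-u,\qquad \Psi_I=0.
\end{equation}
By stationary phase, $\psi$ has the stated form, where $W$ is the critical value and
\[
b=c_0\,D^{-1/2},\qquad D=\Psi_{\xi I}^2-\Psi_{\xi\xi}\Psi_{II}.
\]
Uniqueness is seen by taking logarithms.

We have $W'(u)=\xi(u)$. Differentiating \eqref{eq:crit} gives $\xi'(u)=\Psi_{II}/D$. So $W''/b^2=\Psi_{II}/c_0^2$.

Finally, $I(u)=u+O(u^2)$. Consider the point $z_0=w_0=I(u)^{1/2}$, $z''=w''=0$, with $\xi=\xi(u)$. It is a critical point of $\Phi$. The Hessian in $(z_0,w_0)$ is $\Psi_{II}\left(\begin{smallmatrix}w_0^2&I\\ I&z_0^2\end{smallmatrix}\right)$, so $\detp(\Hess\Phi)=\pm\Psi_{II}$. Lemma \ref{l:critical} now provides $\rho_u$ and \eqref{eq:oneloop}.
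\end{proof}

\section{From Alexander roots to dihedral representations}\label{sec:padic}
In this section we evaluate $\Tt_\beta$ at dihedral representations, and show that identities along branches can be continued to them. Throughout, $p$ is a prime dividing $\det K$ exactly once; it is necessarily odd. After a stabilization we may assume that $n$ is odd.

\subsection{Torsion at a dihedral representation}
Let $Y=\Sigma(K)$, and let $\mathfrak s_0$ be its spin structure. Turaev's torsion is a function $\tau_Y\colon\mathrm{Spin}^c(Y)\to\Q$, invariant under conjugation \cite{Turaev}. For a nontrivial character $\chi$ of $H_1(Y)$, the real number
\[
\hat\tau(Y,\chi)=\sum_{y\in H_1(Y)}\tau_Y(\mathfrak s_0+y)\,\chi(y)
\]
represents the Reidemeister torsion of $Y$ twisted by $\chi$. The latter is defined up to $\pm\chi(H_1(Y))$, and is zero if the twisted complex is not acyclic.

Take a nontrivial Fox $p$-coloring of $K$. We write it as angles $\theta_j\in\frac{2\pi}p\Z$ attached to the $x_j$, with $\theta_1=0$. It gives an irreducible representation
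\begin{equation}\label{eq:dihedral}
x_j\mapsto\begin{pmatrix}i\cos\theta_j&\sin\theta_j\\-\sin\theta_j&-i\cos\theta_j\end{pmatrix}.
\end{equation}
Its adjoint representation is $\mathrm{sgn}\oplus\operatorname{Ind}\chi$, for a character $\chi$ of $H_1(Y)$ of order $p$. We denote \eqref{eq:dihedral} by $\rho_\chi$. The characters of the $\rho_\chi$ are real and form a single Galois orbit.

\begin{lemma}\label{l:dihedral}
We have $\Tt_\beta(\rho_\chi)=\pm\frac12\det K\cdot\hat\tau(Y,\chi)$, with a sign independent of $\chi$.
\end{lemma}

\begin{proof}
Let $\Gamma=\langle x_1,\dots,x_n\mid x_1^2,\dots,x_n^2\rangle$ and $\mathbf x=x_1\cdots x_n$. At $m=i$ we have $T_\rho C_m^n=Z^1(\Gamma;\g)$. So \eqref{eq:complex} is the case $V=\g$ of the complex
\[
C(V)\colon\quad V\longrightarrow Z^1(\Gamma;V)\xrightarrow{\ \beta^*-1\ }Z^1(\Gamma;V)\xrightarrow{\ c\,\mapsto\, c(\mathbf x)\ }V.
\]
We treat the two summands of $\g$ separately.

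For $V=\mathrm{sgn}$, the first map is $\pm(2,\dots,2)$, the last is the alternating sum, and $\beta^*$ is the Burau matrix at $-1$. The torsion is $\pm\frac12\det K$.

Now let $V=\operatorname{Ind}\chi$. The manifold $Y$ is an open book whose page is the double cover of the disk branched at $n$ points. The fundamental group $F$ of the page is the kernel of $\mathrm{sgn}$ on $\Gamma$, and the boundary word is $\mathbf x^2$. Build $Y$ from the mapping torus of a rose, based at the boundary, by adding a $2$-cell and a $3$-cell. After cancelling this $2$-cell against the circle through the base point, the twisted cochain complex of $Y$ is
\[
C_Y\colon\quad \C\longrightarrow Z^1(F;\chi)\xrightarrow{\ \beta^*-1\ }Z^1(F;\chi)\xrightarrow{\ c\,\mapsto\, c(\mathbf x^2)\ }\C.
\]

Choose a basis $e_\pm$ of $V$ on which $F$ acts by $\chi^{\pm1}$ and which $\mathbf x$ interchanges. Let $\mathrm{pr}$ be the $e_+$-coordinate. Define a chain map $C(V)\to C_Y$ by $\mathrm{pr}$ on the first term, by restriction followed by $\mathrm{pr}$ on the middle terms, and by $\mathrm{pr}\circ(1+\mathbf x)$ on the last.

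By Shapiro's lemma, the kernel on each middle term is spanned by the coboundary $\delta e_-$. Counting dimensions, the map is surjective. Its kernel is the complex
\[
\C e_-\xrightarrow{\ \sim\ }\C\,\delta e_-\xrightarrow{\ 0\ }\C\,\delta e_-\xrightarrow{\ \sim\ }\C(e_+-e_-),
\]
which has torsion $\pm1$ in the indicated bases. These bases, with lifts of the bases of $C_Y$, give the same volume up to sign on the two copies of $V$, and likewise on the two middle terms. So $C(V)$ and $C_Y$ have the same torsion up to sign.

This proves the formula up to a sign and a $p$-th root of unity. Both sides are real, so the root of unity may be dropped. Both sides are Galois equivariant, so the sign does not depend on $\chi$.
\end{proof}

\subsection{The residue disk}
Fix an embedding $\bar\Q\subset\bar\Q_p$. Let $\Oo$ be the ring of integers of $\Q_p(i)$; it is unramified over $\Z_p$. Put $\Lambda=\Oo[[x]]$ and $m=i+x$.

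The constant term of $\Delta_K(m^2)\in\Lambda$ has valuation one. The series is nonzero modulo $p$, since $\Delta_K(1)=\pm1$. By Weierstrass preparation it is a unit times an Eisenstein polynomial. We conclude:

\begin{lemma}\label{l:root}
There is an algebraic number $m_0$, congruent to $i$ modulo the maximal ideal of $\bar\Z_p$, such that $m_0^2$ is a simple root of $\Delta_K$.\qed
\end{lemma}

We will consider representations with $\rho(x_1)=\diag(m,m^{-1})$ of two kinds: the $\rho_\chi$, and branches at $m_0$. In both cases elements of $\Lambda$ can be evaluated at $m$. For a branch this is done by Taylor expansion at $m_0$, with values in $k_v[[u^{1/2}]]$, where $k_v$ is the completion of $k(i)$.

\begin{lemma}\label{l:disk}
There are series $f\in\Lambda[[s]]$ and $t_\gamma\in\Lambda[[s]]$, for $\gamma\in\pi$, with the following properties.
\begin{enumerate}
\item For each branch $\rho$ at $m_0$ there is a nonzero $s\in k_v[[u^{1/2}]]$, without constant term, such that $f(x,s)=0$ and $\operatorname{tr}\rho(\gamma)=t_\gamma(x,s)$ for all $\gamma$.
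\item The ring $\mathcal B=\Lambda[[s]]/(f)$ is finite over $\Lambda$.
\item Every $\Oo$-algebra homomorphism $\mathcal B/(x)\to\bar\Q_p$ sends $(t_\gamma)$ to the character of some $\rho_\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_j$ and $c_j$ be the upper right and lower left entries of $X_j$, so that $b_1=c_1=0$. Since $m-m^{-1}$ is a unit in $\Lambda$, the diagonal entries of a matrix in $C_m$ near $\diag(m,m^{-1})$ are power series over $\Lambda$ in $b_jc_j$.

Take the off-diagonal entries of the fixed point equations for $X_2,\dots,X_n$. They have the form
\[
Q_+\mathbf b=O(3),\qquad Q_-\mathbf c=O(3),
\]
and are homogeneous for conjugation by diagonal matrices. The $Q_\pm$ are Alexander matrices, with determinant $\Delta_K(m^2)$ up to a unit. At $x=0$ this determinant has valuation one, so each $Q_\pm$ has corank one over the residue field. Row and column operations over $\Lambda$ thus bring each to the form $\diag(\Delta_K(m^2),1,\dots,1)$.

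By the formal implicit function theorem, all the variables are then power series over $\Lambda$ in two of them, $b$ and $c$. Traces have weight zero, so they are series $t_\gamma$ in $s=bc$. The remaining equation of the same weight as $b$ has the form
\[
b\,f(x,s)=0,\qquad f(x,0)=\Delta_K(m^2).
\]
These conclusions hold for any solution whose off-diagonal entries are topologically nilpotent and whose diagonal entries are near $m^{\pm1}$. If such a solution is irreducible then $b$ and $c$ are nonzero, so $f(x,s)=0$ with $s\ne0$. This proves (1).

The same applies to $\rho_\chi$. Indeed $p$-th roots of unity are congruent to $1$ modulo the maximal ideal, so the matrices \eqref{eq:dihedral} are congruent to $\diag(i,-i)$. Hence $f(0,s)$ has a root in the maximal ideal of $\bar\Z_p$.

The constant term of $f(0,s)$ has valuation one. If $f(0,s)$ were divisible by $p$, it would be $p$ times a unit and would have no such root. So it is a unit times an Eisenstein polynomial, and (2) follows by Weierstrass preparation. An Eisenstein polynomial is irreducible. Therefore all the homomorphisms in (3) are Galois conjugate to the one given by $\rho_\chi$.
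\end{proof}

\begin{proposition}\label{p:continue}
Let $K$ and $K'$ be closures of braids $\beta$ and $\beta'$, with $\Delta_K=\Delta_{K'}$. Let $\rho$ and $\rho'$ be branches at $m_0$ for the two knots, with the same eigenvalue. Suppose that $\Tt_\beta(\rho)=\epsilon\,\Tt_{\beta'}(\rho')$, where $\epsilon=\pm1$. Then there are characters $\chi$ and $\chi'$ of order $p$ such that
\[
\Tt_\beta(\rho_\chi)=\epsilon\,\Tt_{\beta'}(\rho_{\chi'}).
\]
\end{proposition}

\begin{proof}
Lemma \ref{l:disk} gives homomorphisms from $\mathcal B$ and $\mathcal B'$ to $k_v[[u^{1/2}]]$. They agree on $\Lambda$, since the eigenvalues agree. Let $\mathcal D$ be the subring generated by their images. It is a domain, finite over the image of $\Lambda$.

We claim that $\Lambda\to\mathcal D$ is injective. Otherwise $\mathcal D$ would be finite over $\Oo$, by Weierstrass preparation. Its elements would then be algebraic over $\Q_p$, hence constant. This contradicts Lemma \ref{l:disk}(1).

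By the lying-over theorem, $\mathcal D$ has a prime above $(x)$. So there is an $\Oo$-algebra homomorphism $e\colon\mathcal D\to\bar\Q_p$ with $e(x)=0$. By Lemma \ref{l:disk}(3), it sends the characters of $\rho$ and $\rho'$ to those of some $\rho_\chi$ and $\rho_{\chi'}$.

The function $\Tt_\beta$ is regular at $\rho_\chi$. Hence $\Tt_\beta(\rho)$ lies in the localization of $\mathcal D$ at $\ker e$, and $e$ sends it to $\Tt_\beta(\rho_\chi)$. The same holds for $\Tt_{\beta'}$. Applying $e$ to the given identity proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torsion}}
By Proposition \ref{p:loop}, $\Jj_K=\Jj_{K'}$ and $\Delta_K=\Delta_{K'}$. Choose $m_0$ as in Lemma \ref{l:root}. The two knots have the same residue \eqref{eq:psi}, hence the same $W$ and $b$. By Theorem \ref{thm:pole} they have branches at $m_0$ with the same eigenvalue and, up to sign, the same torsion. Proposition \ref{p:continue} and Lemma \ref{l:dihedral} finish the proof.\qed

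\section{Correction terms and mutation}\label{sec:floer}
In this section we deduce Theorem \ref{thm:main}. Besides quoting results from Heegaard Floer theory, we must remove an additive constant and a sign.

\subsection{Results from Heegaard Floer theory}
Let $Y=\Sigma(K)$ with $K$ alternating. We write $d(Y,\mathfrak s)\in\Q$ for the correction terms, which satisfy $d(-Y,\mathfrak s)=-d(Y,\mathfrak s)$. We use the following results.
\begin{enumerate}
\item[(a)] The manifold $Y$ is an L-space: each $\widehat{HF}(Y,\mathfrak s)$ is a copy of $\Z$, in degree $d(Y,\mathfrak s)$. Both $Y$ and $-Y$ bound simply connected negative definite $4$-manifolds \cite{OSbranched}.
\item[(b)] Let $X$ be such a $4$-manifold with boundary $Y$, and let $\mathfrak t$ be a $\mathrm{Spin}^c$ structure on $X$. Then $4d(Y,\mathfrak t|_Y)-c_1(\mathfrak t)^2-b_2(X)$ is a nonnegative integer \cite{OSgraded}.
\item[(c)] For an L-space, $d(Y,\mathfrak s)-2\tau_Y(\mathfrak s)$ is independent of $\mathfrak s$ \cite{Rustamov}; see also \cite{GW}.
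\item[(d)] Two alternating knots are mutants if $\widehat{HF}$ of their double branched covers are isomorphic as absolutely graded, relatively $\mathrm{Spin}^c$-graded groups \cite[Theorem 1.1]{Greene}.
\end{enumerate}
We also use Elkies' theorem: a negative definite unimodular lattice of rank $r$ has a characteristic vector $c$ with $c^2+r\ge0$ \cite{Elkies}.

Since $H^2(Y)$ has odd order, $c_1$ identifies $\mathrm{Spin}^c(Y)$ with $H^2(Y)$. The next lemma is a variant of Greene's lattice gluing argument.

\begin{lemma}\label{l:constant}
Let $Y$ and $Y'$ be double branched covers of alternating knots. Let $\phi\colon H^2(Y)\to H^2(Y')$ be an isomorphism such that $d(Y,y)-d(Y',\phi y)$ is a constant $\kappa$. Then $\kappa=0$.
\end{lemma}

\begin{proof}
By (a), choose negative definite fillings of $Y$ and $-Y'$. Let $L$ and $L'$ be their intersection lattices, so that $L^*/L=H^2(Y)$ and $(L')^*/L'=H^2(Y')$. Let $r$ be the rank of $L\oplus L'$, and put
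\[
U=\{(c,c')\in L^*\oplus(L')^*:[c']=\phi[c]\}.
\]
By (b), every $\mathbf c\in U$ that is characteristic for $L\oplus L'$ satisfies
\begin{equation}\label{eq:glue}
4\kappa-\mathbf c^2-r\in\Z_{\ge0}.
\end{equation}

Each coset of $L\oplus L'$ in $U$ contains such a vector. The zero coset shows that $4\kappa\in\Z$, and then all vectors in $U$ have integral square. Since all denominators are odd, $U$ is an integral lattice. It contains $L\oplus L'$ with index $|H^2(Y)|$, so it is unimodular.

Characteristic vectors of $U$ are characteristic for $L\oplus L'$. So Elkies' theorem and \eqref{eq:glue} give $\kappa\ge0$. Exchanging $Y$ and $Y'$ gives $\kappa\le0$.
\end{proof}

\begin{proposition}\label{p:mutants}
Let $K$ and $K'$ be alternating knots of the same prime determinant $p$. Suppose that $\hat\tau(\Sigma(K),\chi)=\epsilon\,\hat\tau(\Sigma(K'),\chi')$ for some nontrivial $\chi$ and $\chi'$. If $\epsilon=1$ then $K$ is a mutant of $K'$. If $\epsilon=-1$ then $K$ is a mutant of $\bar K'$.
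\end{proposition}

\begin{proof}
Put $Y=\Sigma(K)$ and $Y'=\epsilon\,\Sigma(K')$. Both characters are isomorphisms onto the group of $p$-th roots of unity, so we may put $\phi=(\chi')^{-1}\circ\chi$. By (c), the rational-valued function
\[
y\mapsto d(Y,\mathfrak s_0+y)-d(Y',\mathfrak s_0'+\phi y)
\]
on $H_1(Y)\cong\Z/p$ has vanishing Fourier coefficient at $\chi$. By Galois conjugation the same holds at every nontrivial character, so the function is constant. By Lemma \ref{l:constant} it is zero. Now apply (a) and (d).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Mutants have the same colored Jones polynomials \cite{MT}.

Conversely, suppose that the polynomials of $K$ and $K'$ agree. Then $\det K'=\det K$. By Theorem \ref{thm:torsion} and Proposition \ref{p:mutants}, $K$ is a mutant of $K'$ or of $\bar K'$. Assume the latter. Then $\bar K$ is a mutant of $K'$, so it suffices to show that $K$ is a mutant of $\bar K$.

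By mutation invariance, $\Jj_{\bar K}=\Jj_{K'}=\Jj_K$. By \eqref{eq:mirror}, $\Jj_K$ is therefore even in $h$. Take $m_0$ as in Lemma \ref{l:root}. The residue \eqref{eq:psi} satisfies $\psi(-u,-h)=\psi(u,h)$, so $W$ is odd and $b$ is even.

Let $\rho_u$ be the branch of Theorem \ref{thm:pole}, and let $\rho_{-u}$ be obtained from it by substituting $iu^{1/2}$ for $u^{1/2}$. Since $W'$ is even, the two branches have the same eigenvalue. Since $W''$ is odd, \eqref{eq:oneloop} gives $\Tt_\beta(\rho_u)=-\Tt_\beta(\rho_{-u})$.

Apply Proposition \ref{p:continue} with $\beta'=\beta$. The sign in Lemma \ref{l:dihedral} is now the same on both sides. We obtain characters $\chi$ and $\chi'$ of order $p$ with
\[
\hat\tau(\Sigma(K),\chi)=-\hat\tau(\Sigma(K),\chi').
\]
By Proposition \ref{p:mutants}, $K$ is a mutant of $\bar K$.\qed

\section{Beyond prime determinant}\label{sec:beyond}
We have used primality in two ways. First, $p$ divides $\det K$ only once, which makes the equations in Section \ref{sec:padic} Eisenstein. Second, all nontrivial characters of $H_1(\Sigma(K))$ have order $p$.

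For an alternating knot of squarefree determinant, Theorem \ref{thm:torsion} still gives the Fourier coefficients of the correction terms at all characters of prime order, up to sign and Galois conjugation. If the order of $\chi$ has two distinct prime factors, however, then $\rho_\chi$ remains irreducible modulo every prime. It lies in no abelian residue disk, and our argument does not reach it.

To go further and separate mutants, one must use more of the curve counts of \cite{ES} than their $\mathfrak{sl}_2$ specialization. One must also use more than the double branched cover, which mutation does not change.

\end{document}
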